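\documentclass[leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Lipschitz domains with second-order regularity]{An isocapacitary characterization of the Lipschitz domains with second-order regularity for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the bounded Lipschitz domains in which the Dirichlet problem for the $p$-Laplacian, isotropic or anisotropic, has its stress field in $W^{1,2}$ for every datum in $L^2$. For all $p>1$ and $n\ge2$, the necessary and sufficient condition is a weighted isocapacitary inequality for the oscillation of the normal. It involves neither weak curvatures nor small constants. On $C^{1,\alpha}$ domains it says that the normal is a multiplier of $W^{1/2,2}$. We also deduce that the usual smallness assumption on curvatures in $L^{n-1,\infty}$ can be dropped for the $p$-Laplacian exactly when $p\le n/2$. The main tool is a linear potential estimate for the stress field, valid in every Lipschitz domain.
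\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Dirichlet problem
\begin{equation}\label{pb}
-\dv\A(\nabla u)=f\quad\text{in }\Om,\qquad u=0\quad\text{on }\partial\Om,
\end{equation}
in a bounded Lipschitz domain $\Om\subset\R^n$, $n\ge2$. Here $\A(\xi)=|\xi|^{p-2}\xi$ with $1<p<\infty$, or an anisotropic version of this field. We find all such domains in which the stress field $\A(\nabla u)$ satisfies
\begin{equation}\label{est}
\|\A(\nabla u)\|_{W^{1,2}(\Om)}\le C\|f\|_{L^2(\Om)}\qquad\text{for all }f\in L^2(\Om).
\end{equation}

For the Laplacian, \eqref{est} is classical in smooth and in convex domains \cite{Gr}. Irregular domains were studied by Maz'ya \cite{M67,M73}. Maz'ya \& Shaposhnikova \cite[Chapter 14]{MS} proved \eqref{est} when the gradients of the boundary charts are small multipliers of $W^{1/2,2}$, and obtained partial converses.

The nonlinear theory is due to Cianchi \& Maz'ya. In \cite{CM18} they proved \eqref{est} in convex domains and, for $n\ge3$, in domains whose weak second fundamental form $\mathcal B_\Om$ has small local norm in $L^{n-1,\infty}$. A logarithmic variant of this condition is used in the plane. In \cite{CM19} they assumed, more generally, that $\partial\Om\in W^{2,1}$ and that
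\begin{equation}\label{K}
\lim_{r\to0}\ \sup_{x\in\partial\Om,\ E\subset B_r(x)}\frac{\int_{\partial\Om\cap E}|\mathcal B_\Om|\,d\mathcal H^{n-1}}{\operatorname{cap}(E,B_r(x))}\quad\text{is sufficiently small}.
\end{equation}
See \cite{BCDM} for further results on systems and \cite{ACCFM} for anisotropic equations. The proofs integrate by parts in smooth approximating domains and absorb a boundary integral containing $\mathcal B_\Om$. Antonini \cite{A} constructed approximating domains for which the quotient in \eqref{K} stays under control.

Examples show that the limit in \eqref{K} cannot be allowed to be arbitrary. Still, \eqref{K} is not necessary, and for $p\neq2$ the method leaves two large classes of domains undecided: nonconvex domains without weak curvatures, and domains whose curvatures are too large to be absorbed. Even in cones, the recent paper \cite{APPP} obtains only weighted estimates when the curvature is large. By contrast, the interior theory now covers data in $L^q$ for $1<q\le2$ and slightly beyond \cite{DKM}.

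We show that a modified form of \eqref{K} is necessary and sufficient. The curvature is replaced by the squared oscillation of the normal at all scales. Both the measure and the capacity are weighted by the squared stress of one fixed positive solution. Finally, smallness is replaced by finiteness. In this way the nonlinear estimate \eqref{est} becomes equivalent to a single linear trace inequality. To our knowledge, no characterization was known for any $p\ne2$. The proof uses the comparison principle throughout, and does not cover systems or Neumann problems.

\subsection*{Plan of the paper}
Section \ref{s:not} contains the definitions and Section \ref{s:main} the statements. Section \ref{s:aux} collects standard tools. In Section \ref{s:quot} we study quotients of solutions near the boundary, and in Section \ref{s:pot} we derive the potential estimate. In Section \ref{s:app} we approximate $\Om$ by smooth domains and prove a second-order inequality in which no curvature appears. The characterization is proved in Section \ref{s:proof}, and its consequences in Section \ref{s:cor}.

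\section{Basic notation and definitions}\label{s:not}

\begin{itemize}
\item $H$ is a norm on $\R^n$, smooth away from the origin, with $\nabla^2H^2$ positive definite there, and $\A=\frac1p\nabla H^p$. Thus $\A$ is an odd homeomorphism of $\R^n$, homogeneous of degree $p-1$, and $\nabla\A(\xi)$ is symmetric with eigenvalues comparable to $|\xi|^{p-2}$. Consequently
\begin{equation}\label{lin}
\A(\xi)-\A(\zeta)=a(\xi,\zeta)(\xi-\zeta),
\end{equation}
where $a(\xi,\zeta)$ is symmetric with eigenvalues comparable to $(|\xi|+|\zeta|)^{p-2}$. Solutions of $\dv\A(\nabla h)=0$ are called $\A$-harmonic.

\item $\Om$ is a bounded Lipschitz domain with diameter $d_\Om$ and outer unit normal $\nu$, and $\delta(x)=\operatorname{dist}(x,\partial\Om)$. A \emph{chart} is an orthogonal coordinate system centered at a boundary point, near which $\Om=\{x_n>\phi(x')\}$ with $\phi$ $L$-Lipschitz. The number $L$ is fixed. In a chart we write
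\[
[x',t]=(x',\phi(x')+t),\qquad Z_r(z')=\{[x',t]:|x'-z'|<r,\ 0<t<r\},\qquad Z_r=Z_r(0').
\]
At $[x',t]$ we have $\delta\le t\le(1+L)\delta$. Balls of $\R^{n-1}$ are denoted by $B'_r$.

\item We fix a small $r_0\in(0,1)$ and finitely many charts whose boxes $Z_{r_0/2}$ cover all points of $\Om$ close to $\partial\Om$. We take $r_0$ so small that the fixed enlargements of these boxes used below stay in their charts, and in the strip $\{\delta<\delta_0\}$ of Proposition \ref{p:nondeg}.

\item $T_ku=\max\{-k,\min\{u,k\}\}$, and $\mathcal M$ is the Hardy--Littlewood maximal operator, acting on functions extended by zero. We fix a mollifier $\rho\ge0$ supported in $B_1'$, and set $\rho_r=r^{1-n}\rho(\cdot/r)$.

\item The positive constants $c,C$, and those implicit in $\approx$, may depend on $n,p,H,\Om$, on the function $f_0$ below, and on the constants in the current hypotheses.
\end{itemize}

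For bounded $f$, problem \eqref{pb} has a unique weak solution $u_f\in W_0^{1,p}(\Om)\cap C(\overline\Om)$. For $f\in L^1(\Om)$ we use the generalized solution \cite{B6,CM17}, as in \cite{CM18,ACCFM}. Its truncations belong to $W^{1,p}_0(\Om)$, and $\nabla T_ku_f=\mathbf 1_{\{|u_f|<k\}}\nabla u_f$. We write $\sigma_f=\A(\nabla u_f)$. If bounded functions $f_j$ tend to $f$ in $L^1$, then $u_{f_j}\to u_f$ in measure and $\sigma_{f_j}\to\sigma_f$ in $L^1$. The map $f\mapsto u_f$ is order preserving, and
\begin{equation}\label{L1}
\|\sigma_f\|_{L^1}\le C(n,p,H)|\Om|^{1/n}\|f\|_{L^1}.
\end{equation}
Testing with $\eta T_ku_{f_j}$ and passing to the limit gives, for Lipschitz $\eta\ge0$,
\begin{equation}\label{trunc}
\int_\Om\eta|\nabla T_ku_f|^p\,dx\le Ck\int_\Om\big(\eta|f|+|\sigma_f||\nabla\eta|\big)\,dx.
\end{equation}

\begin{definition}[Oscillation of the normal]
For $x\in\Om$ let $\Delta(x)=\partial\Om\cap B_{2(1+L)\delta(x)}(x)$, and set
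\[
\beta(x)=\Big(\fint_{\Delta(x)}\fint_{\Delta(x)}|\nu(y)-\nu(z)|^2\,d\mathcal H^{n-1}(y)\,d\mathcal H^{n-1}(z)\Big)^{1/2},\qquad \kappa(x)=\frac{\beta(x)}{\delta(x)}.
\]
\end{definition}

The function $\kappa$ is a difference quotient of $\nu$ at scale $\delta(x)$. It is defined in every Lipschitz domain, and $\kappa\le2/\delta$.

\begin{definition}[Weight and capacity]
Fix a ball $B_0\Subset\Om$ and a nonzero function $0\le f_0\in C_c^\infty(B_0)$. Let $U=u_{f_0}$, and set
\[
w=\Big(\frac U\delta\Big)^{p-1},\qquad w(x,r)=\Big(\frac1r\sup_{\Om\cap B_r(x)}U\Big)^{p-1},\qquad d\mu=w^2\kappa^2\,dx,\qquad \E(v)=\int_\Om w^2|\nabla v|^2\,dx.
\]
For a compact set $E\subset\Om\setminus\overline{B_0}$ we define
\[
\operatorname{cap}_w(E)=\inf\big\{\E(v):v\in C^{0,1}_{\rm loc}(\Om),\ v=0\text{ on }B_0,\ v\ge1\text{ on }E\big\}.
\]
\end{definition}

No condition is imposed on $v$ at $\partial\Om$. We shall see that $w\approx|\A(\nabla U)|$ near $\partial\Om$.

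\section{Main results}\label{s:main}

\begin{theorem}\label{t:main}
Let $\Om\subset\R^n$ be a bounded Lipschitz domain, $n\ge2$, and let $1<p<\infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\A(\nabla u_f)\in W^{1,2}(\Om)$ for every $f\in L^2(\Om)$.
\item[(ii)] Estimate \eqref{est} holds.
\item[(iii)] There is a constant $C$ such that
\begin{equation}\label{iso}
\int_Ew^2\kappa^2\,dx\le C\operatorname{cap}_w(E)\qquad\text{for all compact sets }E\subset\Om\setminus\overline{B_0}.
\end{equation}
\end{enumerate}
\end{theorem}

In particular, (iii) does not depend on the choice of $B_0$, $f_0$ and $L$. The weight cannot be omitted. At a planar corner placed at the origin, $\kappa\approx1/|x|$ around the bisector whether the corner is convex or re-entrant. The two cases are told apart by $w$, which vanishes at the vertex in the first and blows up in the second.

The step from the nonlinear problem to the linear condition \eqref{iso} is provided by the next result, which needs no assumption on the Lipschitz domain.

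\begin{theorem}\label{t:pot}
For every $f\in L^1(\Om)$ and every $x\in\Om$,
\[
\fint_{B_{\delta(x)/8}(x)}|\A(\nabla u_f)|\,dy\le C\,w(x)\int_{\delta(x)}^{2d_\Om}\frac1{w(x,r)}\Big(\int_{\Om\cap B_r(x)}|f|\,dy\Big)\frac{dr}{r^n}.
\]
\end{theorem}

When $w\approx1$, the right-hand side is a truncated Riesz potential, as in the interior estimate of Kuusi \& Mingione \cite{KM}. See \cite{DZ} for global gradient bounds in smoother domains, and \cite{AKS} for a boundary Harnack principle with right-hand side when $L$ is small.

\medskip
\noindent\textbf{Outline of the proof.}
On the boundary, $\sigma_f$ is parallel to $\A(\nu)$. Together with a null Lagrangian, this gives
\[
\|\sigma_f\|_{W^{1,2}}\le C\|f\|_{L^2}+C\|\kappa\sigma_f\|_{L^2}.
\]
The last term is not small, so we estimate it directly. We compare $u_f$ with multiples $M_jU$ on a sequence of shrinking balls, and show that the increments of $M_j^{p-1}$ are linear in $f$. This proves Theorem \ref{t:pot}. Under \eqref{iso}, the potential in that theorem has a majorant $v$ with $\E(v)\le C\|f\|_{L^2}^2$, and (ii) follows. Conversely, given $v\ge0$ with $\E(v)<\infty$, we construct $f\in L^2$ such that $(u_f/U)^{p-1}$ dominates a regularization of $v$. A Hardy inequality for fields with boundary direction $\A(\nu)$ then shows that $v\in L^2(\mu)$.

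\medskip
We give three applications. The first is a test on balls.

\begin{corollary}\label{c:balls}
Consider the condition
\begin{equation}\label{balls}
\int_{\Om\cap B_r(y)}\Big(\frac r\delta\Big)^{\e}w^2\kappa^2\,dx\le Cr^{n-2}w(y,r)^2\qquad\text{for all }y\in\partial\Om,\ 0<r<d_\Om.
\end{equation}
With $\e=0$ it is necessary for \eqref{est}. With any $\e>0$ it is sufficient.
\end{corollary}

The other two are purely geometric.

\begin{corollary}\label{c:holder}
Let $\partial\Om\in C^{1,\alpha}$ for some $\alpha\in(0,1)$. Then \eqref{est} holds if and only if multiplication by $\nu$ is bounded on $W^{1/2,2}(\partial\Om)$. In particular, for all $p$ and $H$, it holds whenever $\alpha>1/2$, and it fails in some $C^{1,1/2}$ domains.
\end{corollary}

\begin{corollary}\label{c:large}
Let $n\ge3$, and assume that the charts of $\partial\Om$ have second derivatives in $L^{n-1,\infty}$, of any size. Then \eqref{est} holds if $1<p\le n/2$. If in addition $\partial\Om\in C^1$, it holds for all $p>1$. For every $p>n/2$ there is a Lipschitz domain with second derivatives in $L^{n-1,\infty}$ in which \eqref{est} fails for the $p$-Laplacian.
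\end{corollary}

\section{Auxiliary results}\label{s:aux}

We use the following known facts.

\smallskip
\noindent(A) \emph{Interior estimates} \cite{HKM,T}. The comparison principle holds. For some $q>p-1$, nonnegative supersolutions in $B_{4r}$ satisfy $(\fint_{B_{2r}}h^q)^{1/q}\le C\inf_{B_r}h$. Solutions with bounded data satisfy local $C^{1,\alpha}$ estimates. They are smooth where the datum is smooth and the gradient does not vanish. A nonnegative $\A$-harmonic function in $B_r(x)$ satisfies Harnack's inequality and
\begin{equation}\label{grad}
|\nabla h(x)|\le Ch(x)/r.
\end{equation}
For large $\gamma$, the function $|x|^{-\gamma}$ is a subsolution away from the origin. This gives Hopf's lemma and the usual barrier at an exterior ball.

\smallskip
\noindent(B) \emph{Boundary estimates} \cite{HKM,AS}; see also \cite[Section 2]{ALV}. Let $G$ be positive and $\A$-harmonic in $\Om\cap B_R(y)$, $y\in\partial\Om$, and vanish continuously on $\partial\Om\cap B_R(y)$. There are $\alpha_0\in(0,1)$ and $\alpha_1\ge1$ such that, in a chart and for $r\le R/C$,
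\begin{gather}
c\Big(\frac\delta r\Big)^{\alpha_1}\le\frac{G}{G(y+re_n)}\le C\Big(\frac\delta r\Big)^{\alpha_0}\quad\text{in }\Om\cap B_r(y),\label{growth}\\
\int_{\Om\cap B_r(y)}\Big(\frac G\delta\Big)^p dx\le Cr^{n-p}G(y+re_n)^p.\label{cacc}
\end{gather}
The first line combines Harnack chains, boundary H\"older continuity and the Carleson estimate. The second then follows from the inequalities of Caccioppoli and Hardy. The ball $B_r(y)$ may be replaced by any fixed multiple of it. In particular, $w([x',0],Cr)\approx w[x',r]$.

\smallskip
\noindent(C) \emph{Smooth domains.} If $D$ is a bounded smooth domain and $f\in C_c^\infty(D)$, the solution of \eqref{pb} in $D$ belongs to $C^1(\overline D)$ \cite{Li88}, and its stress field belongs to $W^{1,2}(D)$ \cite{CM18,ACCFM}.

\smallskip
\noindent(D) \emph{Absorption} \cite[Lemma 6.1]{Gi}. Let $S\ge0$ be bounded on $[a_0,b_0]$. If $S(a)\le\frac34S(b)+A(b-a)^{-\gamma}$ whenever $a<b$, then $S(a_0)\le C_\gamma A(b_0-a_0)^{-\gamma}$.

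\smallskip
We also need a standard interior bound.

\begin{lemma}\label{l:int}
If $f$ is bounded and $B_{4r}\subset\Om$, then
\[
\fint_{B_r}|\sigma_f|\,dx\le C\Big(\frac1r\inf_{B_r}u_{|f|}\Big)^{p-1}+Cr\fint_{B_{2r}}|f|\,dx.
\]
\end{lemma}

\begin{proof}
By scaling we may assume that $r=1$, $\inf_{B_1}u_{|f|}\le1$ and $\int_{B_2}|f|\le1$. Let $u=u_f$. Since $|u|\le u_{|f|}$, (A) gives $\int_{B_2}(1+|u|)^q\le C$, where $q=(1+\gamma)(p-1)$ and $\gamma>0$. Test the equation with $\eta^p(1-(1+|u|)^{-\gamma})\operatorname{sign}u$, where $\eta$ is a cutoff between $B_1$ and $B_2$. Young's inequality yields $\int_{B_1}|\nabla u|^p(1+|u|)^{-1-\gamma}\le C$. Finally, $|\nabla u|^{p-1}\le|\nabla u|^p(1+|u|)^{-1-\gamma}+(1+|u|)^q$.
\end{proof}

\section{Quotients and nondegeneracy}\label{s:quot}

We call a function $G$ as in (B) \emph{nondegenerate} if $|\nabla G|\approx G/\delta$. Fix such a function and a radius $r\le R/C$. To \emph{normalize at scale $r$} means to translate, dilate and multiply $G$ by a constant, so that $y=0$, $r=1$ and $G(e_n)=1$. The next two lemmas are stated in this normalization, with constants independent of the original scale. We put
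\[
\Om_t=\Om\cap B_t,\qquad O=\Om\cap(B_1\setminus\overline{B_{1/4}}),\qquad\lambda=(G/\delta)^{p-2},\qquad dm=G^2\lambda\,dx.
\]
Since $G\lambda=\delta(G/\delta)^{p-1}$ and $G^2\lambda=\delta^2(G/\delta)^p$, estimate \eqref{cacc} gives
\begin{equation}\label{mass}
\int_{\Om_1}G\lambda\,dx\le C,\qquad m(\Om_1\cap\{\delta\le\e\})\le C\e^2.
\end{equation}

\begin{lemma}\label{l:sob}
There is $\chi>1$ such that, for all Lipschitz functions $\psi$ with compact support in $\Om_1$,
\[
\int\lambda\frac{\psi^2}{\delta^2}\,dx+\Big(\int\Big|\frac\psi G\Big|^{2\chi}dm\Big)^{1/\chi}\le C\int\lambda|\nabla\psi|^2\,dx.
\]
\end{lemma}

\begin{proof}
Testing the equation of $G$ with $\psi^2/G$ gives
\[
\int|\nabla G|^p\frac{\psi^2}{G^2}\le C\int|\nabla G|^{p-1}\frac{|\psi|}G|\nabla\psi|.
\]
The Cauchy--Schwarz inequality and nondegeneracy then bound the first term.

Let $Q$ be a Whitney cube of $\Om$ which meets $\Om_1$, and let $\ell$ be its side. Both $G$ and $\lambda$ are comparable to constants on $Q$. For $\chi$ close to $1$, Sobolev's inequality therefore gives
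\[
m(Q)\,\ell^{-2}\Big(\fint_Q|\psi/G|^{2\chi}dx\Big)^{1/\chi}\le C\int_Q\lambda\Big(|\nabla\psi|^2+\frac{\psi^2}{\delta^2}\Big)dx.
\]
By \eqref{growth}, $m(Q)\ge c\ell^{\gamma}$ for a fixed $\gamma>0$. If $\gamma(1-1/\chi)\le2$, it follows that $m(Q)^{1/\chi}\le Cm(Q)\ell^{-2}$. Now sum over $Q$, using $(\sum a_Q)^{1/\chi}\le\sum a_Q^{1/\chi}$.
\end{proof}

The point of the next lemma is that the constant does not depend on the level $k$.

\begin{lemma}\label{l:sup}
Let $0<s\le1$. Let $h\ge0$ be $\A$-harmonic in $O$ and vanish continuously on $\partial\Om\cap(B_1\setminus\overline{B_{1/4}})$. Then, for every $k\ge0$ and either sign,
\[
\sup_{\Om\cap\partial B_{1/2}}\Big(\frac hG-k\Big)_\pm\le C_1\Big\|\Big(\frac hG-k\Big)_\pm\Big\|_{L^s(O,m)},
\]
with $C_1$ independent of $h$ and $k$.
\end{lemma}

\begin{proof}
We begin with the plus sign. Fix $\e>0$ and let $v=(h-\e)/G$. For $a\in[\frac1{16},\frac18]$ set
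\[
O_a=\Om\cap\{||x|-\tfrac12|<a\},\qquad S(a)=\sup_{O_a}(v-k)_+.
\]
Since $v<0$ near $\partial\Om$, the function $S$ is bounded. Fix $a<b$ with $S(b)>0$, and put $\tau=b-a$ and $l_0=k+S(b)/2$. For $l\ge l_0$ we have $v\le2l$ in $O_b$.

Let $x\in O_{a+\tau/2}$ satisfy $v(x)>l$. By Harnack's inequality for $G$, the $\A$-harmonic function $ClG(x)-(h-\e)$ is nonnegative in $B_{\tau\delta(x)/2}(x)$. Hence \eqref{grad} gives
\begin{equation}\label{ell}
c\,l\,G/\delta\le|\nabla h|+l|\nabla G|\le C\tau^{-1}l\,G/\delta\qquad\text{at }x.
\end{equation}
Let $\psi=G(v-l)_+=(h-\e-lG)_+$, and let $\eta$ be a cutoff which vanishes in $\Om\setminus O_{a+\tau/2}$. Test the difference of the equations of $h$ and $lG$ with $\eta^2\psi$, and use \eqref{lin} and \eqref{ell}. The factor $l^{p-2}$ cancels, and we find
\[
\int\lambda|\nabla(\eta\psi)|^2\,dx\le C\tau^{-\gamma}\int\lambda\psi^2|\nabla\eta|^2\,dx.
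\]
Here and below, $\gamma$ denotes various fixed exponents. By Lemma \ref{l:sob},
\[
\Big(\int\big(\eta(v-l)_+\big)^{2\chi}dm\Big)^{1/\chi}\le C\tau^{-\gamma}\int(v-l)_+^2|\nabla\eta|^2\,dm\qquad\text{for all }l\ge l_0.
\]

We now run De Giorgi's iteration. For $d>0$, let $Y_i$ be the integral of $(v-l_0-d+2^{-i}d)_+^2$ over $O_{a+2^{-i-1}\tau}$ with respect to $m$. The inequalities of H\"older and Chebyshev give
\[
Y_{i+1}\le C^{i+1}\tau^{-\gamma}(Y_i/d^2)^{1-1/\chi}\,Y_i.
\]
Thus $Y_i\to0$ as soon as $d\ge C\tau^{-\gamma}Y_0^{1/2}$. Writing $I=\|(v-k)_+\|_{L^s(O,m)}$, we conclude that
\[
S(a)\le\tfrac12S(b)+C\tau^{-\gamma}S(b)^{1-s/2}I^{s/2}\le\tfrac34S(b)+C\tau^{-2\gamma/s}I.
\]
Apply (D) and let $\e\to0$.

For the minus sign, take $v=(h+\e)/G$ and $\psi=G(l-v)_+$ with $l\le k$. This function vanishes near $\partial\Om$, and vanishes identically if $l\le0$. On $\{v<l\}\cap O_{1/8}$, estimate \eqref{grad} gives $|\nabla h|\le Ch/\delta\le ClG/\delta$. So \eqref{ell} holds again, and the same argument applies.
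\end{proof}

For the $p$-Laplacian, the following proposition is due to Lewis \& Nystr\"om \cite{LN07,LN10}; for anisotropic extensions of their theory see \cite{ALV} and the references there. Lemma \ref{l:sup} allows a short proof, which we include. Step 1 follows the starlike ring construction of \cite{LN07}, and the use of a thin strip in Step 2 is close to \cite{DS}.

\begin{proposition}\label{p:nondeg}
There is $\delta_0>0$ such that $U$ is smooth and $\A$-harmonic in $\Om\cap\{\delta<\delta_0\}$, where it satisfies $|\nabla U|\approx U/\delta$ and $|\nabla^2U|\le CU/\delta^2$.
\end{proposition}

\begin{proof}
By compactness, \eqref{grad} and Schauder estimates on Whitney balls, it suffices to prove that $|\nabla U|\ge cU/\delta$ near a given boundary point. Take a chart centered at this point.

\emph{Step 1: there is a nondegenerate solution.} For small $R$ let
\[
D=\{|x'|<R,\ \phi(x')<x_n<(3L+4)R\}\subset\Om\setminus B_0,
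\]
and let $B$ be the closed ball with radius $R/2$ and center $z_0=(3L+3)Re_n$. Then $D$ is starshaped with respect to each point of $B$. Let $G$ be $\A$-harmonic in $D\setminus B$, equal to $1$ on $B$ and to $0$ on $\partial D$.

For $z\in B$ and $0<t<1$, the function $G_t(x)=G(z+t(x-z))$ is a nonnegative supersolution in $D$ which equals $1$ on $B$. Hence $G_t\ge G$, and so $(z-x)\cdot\nabla G(x)\ge0$. Varying $z$, we get $\partial_nG\ge c|\nabla G|$ in $\Om_{R/4}$.

Next take $z=z_0$ and $t$ close to $1$. On the sphere $|x-z_0|=R/(2t)$ we have $G_t=1$, and $G\le1-c(1-t)$ by Hopf's lemma. By comparison, $G_t\ge(1+c(1-t))G$ outside this sphere. Hence $(z_0-x)\cdot\nabla G\ge cG>0$, and $G$ is smooth in $D\setminus B$.

Differentiating the equation, we see that $(\partial_nG)^{p-1}$ is a positive solution in $\Om_{R/4}$ of the divergence form equation with matrix $(\partial_nG)^{2-p}\nabla\A(\nabla G)$. This matrix is uniformly elliptic, so Moser's Harnack inequality applies. By \eqref{growth}, there is $\theta\in(0,1)$ with $G[x',\theta t]\le\frac12G[x',t]$ near the origin. Thus
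\[
G[x',t]\le2\int_{\theta t}^t\partial_nG[x',\tau]\,d\tau\le Ct\,\partial_nG[x',t],
\]
and $G$ is nondegenerate near the origin.

\emph{Step 2: the quotient $v=U/G$ has a positive limit at the origin.} Comparison in $D\setminus B$ gives $v\ge c$. Lemma \ref{l:sup} with $k=0$ and $s=1$, together with \eqref{mass}, bounds $v$ on a small sphere. By comparison, $v\le C$ inside that sphere.

Fix $\Lambda$ so large that points of $\Om_r$ can be joined by Harnack chains in $\Om_{\Lambda r}$. For small $r$, let $K$ and $k$ be the supremum and the infimum of $v$ in $\Om_{\Lambda r}$. By \eqref{lin} and \eqref{grad}, the nonnegative functions $KG-U$ and $U-kG$ solve linear equations whose matrices have eigenvalues comparable to $(G/\delta)^{p-2}$. They therefore satisfy Harnack's inequality on Whitney balls.

At $re_n/2$, one of $K-v$ and $v-k$ is at least $(K-k)/2$. Suppose it is the first; the other case is symmetric. For each $\e>0$ we then have $v\le K-d$ in $\Om_r\cap\{\delta>\e r\}$, where $d=c_\e(K-k)$. Lemma \ref{l:sup} with $s=1$ and \eqref{mass} give
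\[
v-(K-d)\le C\e^2d\qquad\text{on }\Om\cap\partial B_{r/2}.
\]
Fix $\e$ with $C\e^2\le1/2$. By comparison, $v\le K-d/2$ in $\Om_{r/2}$. So the oscillation of $v$ decreases by a fixed factor from $\Om_{\Lambda r}$ to $\Om_{r/2}$, and $v$ has a limit $k_0>0$ at the origin.

\emph{Step 3.} Rescale $B_{\delta(x)/4}(x)$ to unit size. As $x\to0$, the functions $(U-k_0G)/G(x)$ tend to zero uniformly on this ball and stay bounded in $C^{1,\alpha}$. Hence $|\nabla U-k_0\nabla G|=o(G/\delta)$ at $x$, and the claim follows from Step 1.
\end{proof}

\section{Proof of Theorem \ref{t:pot}}\label{s:pot}

We use the notation of Section \ref{s:quot} with $G=U$. When normalizing, we multiply $u$ and $U$ by the same constant, so that their quotient is unchanged. Fix
\[
s=\tfrac12\min\{1,p-1\},\qquad dm'=G\lambda\,dx\ \text{ on }\Om_1.
\]
We have $m'(\Om_1)\le C$ by \eqref{mass}, and $G^{-s}dm\le C\,dm'$. Hence, for $\psi\ge0$ and $b\ge0$,
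\begin{equation}\label{weak}
m'(\{\psi>l\})\le C(b/l)^{2s}\ \text{ for all }l>b\qquad\Longrightarrow\qquad\|\psi/G\|_{L^s(\Om_1,m)}\le Cb.
\end{equation}
Note also that the density of $m'$ is bounded by $C\lambda\delta^{-2}$ and by $C\delta^{-p}$.

The next lemma is one step of the iteration. Replacing a solution by an $\A$-harmonic function in an annulus is a device from the proofs of the Wolff potential estimate in \cite{TW,KK}.

\begin{lemma}\label{l:step}
In the normalized setting, let $u=u_f$ with $f\ge0$ bounded, and let $b=\int_{\Om_1}f$. Suppose that $k\ge0$ and $M>0$ satisfy
\[
M\ge k+C_1\|(u/G-k)_+\|_{L^s(\Om_1,m)},\qquad M^{p-1}\ge b.
\]
Then $\|(u/G-M)_+\|_{L^s(\Om_{1/4},m)}\le CM^{2-p}\,b$.
\end{lemma}

\begin{proof}
After dividing $u$ by $M$, we may assume that $M=1$ and $b\le1$. Let $h$ be $\A$-harmonic in $O$ with $u-h\in W^{1,p}_0(O)$, and put $h=u$ outside $O$. Then $0\le h\le u$, and Lemma \ref{l:sup} gives $h\le G$ on $\Om\cap\partial B_{1/2}$. Therefore
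\[
\psi=(h-G)_+\mathbf 1_{\Om_{1/2}}\in W_0^{1,p}(\Om_{1/2}),\qquad\psi=(u-G)_+\ \text{ in }\Om_{1/4}.
\]

Let $l>0$ and $\zeta=T_l\psi/l$. Test the difference of the equations of $u$ and $h$ in $O$ with $(1-\zeta)\min\{(u-h)/\e,1\}$. Drop the term which is nonnegative by monotonicity, and let $\e\to0$. Since $\nabla u=\nabla h$ a.e.\ on $\{u=h\}$, we obtain
\[
-\int\big(\A(\nabla u)-\A(\nabla h)\big)\cdot\nabla\zeta\,dx\le\int_{\Om_1}f(1-\zeta)\,dx.
\]
Adding $\int\A(\nabla u)\cdot\nabla\zeta=\int f\zeta$ gives $\int\A(\nabla h)\cdot\nabla\zeta\le b$. Now subtract the equation of $G$ and use \eqref{lin}:
\begin{equation}\label{en}
\int_{\Om_{1/2}}\big(|\nabla G|+|\nabla T_l\psi|\big)^{p-2}|\nabla T_l\psi|^2\,dx\le C\,l\,b.
\end{equation}

Let $p\ge2$. By \eqref{cacc} and density, the Hardy inequality of Lemma \ref{l:sob} applies to $T_l\psi$. It gives $\int\lambda\delta^{-2}(T_l\psi)^2\le Clb$, so $m'(\{\psi>l\})\le Cb/l$.

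Let $p<2$. Distinguish the sets where $|\nabla T_l\psi|$ is larger or smaller than $|\nabla G|$, and use H\"older's inequality and \eqref{cacc} on the second. Then \eqref{en} gives $\int|\nabla T_l\psi|^p\le C(lb+(lb)^{p/2})$. By the classical Hardy inequality, and since $b\le1$,
\[
m'(\{\psi>l\})\le C\big(b\,l^{1-p}+(b/l)^{p/2}\big)\le C(b/l)^{p-1}\qquad\text{for }l>b.
\]
In both cases \eqref{weak} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pot}]
By approximation we may assume that $f$ is bounded and nonzero. We claim that, for $x=[x',t]\in Z_{r_0}$ and $y=[x',0]$,
\begin{equation}\label{potchart}
\fint_{B_{\delta(x)/8}(x)}|\sigma_f|\le Cw(x)\Big(\|f\|_{L^1}+\int_t^{r_0}\frac1{w[x',r]}\Big(\int_{\Om\cap B_r(y)}|f|\Big)\frac{dr}{r^n}\Big).
\end{equation}
At points with $\delta(x)\ge c$, the first term on the right suffices by \eqref{L1}. The claim implies the theorem. Indeed, $B_r(y)\subset B_{2r}(x)$ and $w(x,2r)\le Cw[x',r]$ for $t\le r\le r_0$, while the range $d_\Om<r<2d_\Om$ accounts for $\|f\|_{L^1}$.

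So let $t<r_0/64$ and $u=u_{|f|}$. Set $r_j=4^{-j}r_0$, and choose $J\ge1$ with $2t\le r_{J+1}<8t$. Let $\|\cdot\|_{(j)}$ be the quasinorm of $L^s(\Om_1,m)$ after normalization at the point $y$ and the scale $r_j$. At this scale, the number $b$ of Lemma \ref{l:step} is
\[
b_j=\frac{r_j^{p-n}}{U[x',r_j]^{p-1}}\int_{\Om\cap B_{r_j}(y)}|f|\ \approx\ \frac{r_j^{1-n}}{w[x',r_j]}\int_{\Om\cap B_{r_j}(y)}|f|.
\]
Thus $P=\|f\|_{L^1}+\sum_{j=1}^Jb_j$ is bounded by a constant times the bracket in \eqref{potchart}.

By \eqref{trunc} with $\eta=1$ and Hardy's inequality, $\int_{\{u>l\}}\delta^{-p}\le Cl^{1-p}\|f\|_{L^1}$. Hence \eqref{weak} gives $\|u/U\|_{(1)}\le CP^{1/(p-1)}$. Lemma \ref{l:step} therefore applies at scale $r_1$, with $k=0$ and $M=M_1=CP^{1/(p-1)}$.

Suppose that it applies at scale $r_j$ with $M=M_j\ge M_1$. Since $U[x',r_j]\approx U[x',r_{j+1}]$, we get
\[
\|(u/U-M_j)_+\|_{(j+1)}\le C_2M_j^{2-p}b_j.
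\]
If $j<J$, the lemma then applies at scale $r_{j+1}$, with $k=M_j$ and
\[
M_{j+1}=M_j\big(1+C_1C_2M_j^{1-p}b_j\big).
\]
As $M_j^{1-p}b_j\le1$, we have $M_{j+1}^{p-1}\le M_j^{p-1}+Cb_j$. Summing, we find $M_J^{p-1}\le CP$, and so $\|u/U\|_{(J+1)}\le CP^{1/(p-1)}$.

At scale $r_{J+1}$, the ball $B_{\delta(x)/8}(x)$ lies in $\Om_1$ and has $m$-measure at least $c$. Therefore the infimum of $u$ on this ball is at most $CU(x)P^{1/(p-1)}$. Now \eqref{potchart} follows from Lemma \ref{l:int}, whose last term is controlled by the range $2t<r<4t$ of the integral.
\end{proof}

\section{Smooth approximation without curvatures}\label{s:app}

We mollify each chart at a scale proportional to the distance from the boundary, as is usual for regularized distances \cite{Li85}. We then glue the results by a partition of unity and use transversality, as in \cite{A}.

\begin{lemma}\label{l:dist}
In a strip $\Om\cap\{\delta<\delta_1\}$ there is a smooth function $d$ such that
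\[
d\approx\delta,\qquad|\nabla d|\le C,\qquad|\nabla^2d|\le C(1+\kappa),\qquad\partial_nd\ge c\ \text{ in each box }Z_{r_0}.
\]
\end{lemma}

\begin{proof}
Let $\e=1/(2+2L)$. In the $j$-th chart set
\[
\Phi(x',t)=t+\int\phi(x'+\e tz')\rho(z')\,dz'.
\]
Since $\frac12\le\partial_t\Phi\le\frac32$, the equation $\Phi(x',d_j(x))=x_n$ defines a smooth function $d_j$ with bounded gradient, and $\frac12d_j\le x_n-\phi(x')\le\frac32d_j$. In particular $d_j\approx\delta$, and the graph of $\phi$ over $B'_{\e d_j(x)}(x')$ lies in $\Delta(x)$.

The Hessian of $\Phi$ does not change if an affine function is subtracted from $\phi$. Putting one derivative on the kernel, we find
\[
|\nabla^2\Phi(x',t)|\le\frac Ct\inf_{a\in\R^{n-1}}\fint_{B'_{\e t}(x')}|\nabla\phi-a|\,dz'.
\]
As $\nabla\phi$ is a Lipschitz function of $\nu$, implicit differentiation gives $|\nabla^2d_j|\le C\kappa$.

The vector $\nabla d_j=(-\nabla_{x'}\Phi,1)/\partial_t\Phi$ is an integral of $-\nu$ against a positive measure on $\Delta(x)$ of mass comparable to $1$. In every chart, $-\nu\cdot e_n\ge(1+L^2)^{-1/2}$. Hence $\partial_nd_j\ge c$ also in the coordinates of any overlapping chart. Let $\{\xi_j\}$ be a smooth partition of unity near $\partial\Om$, subordinate to the charts, and put $d=\sum\xi_jd_j$. Since $\sum d_j\nabla\xi_j=O(\delta)$, this function has the stated properties.
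\end{proof}

For small $\tau>0$, the sets $\Om^\tau=\Om\setminus\{d\le\tau\}$ are smooth domains. They are uniformly Lipschitz, and they increase to $\Om$ as $\tau\to0$.

\begin{proposition}\label{p:reilly}
Assume that $\mu(\Om)<\infty$, and let $f\in C_c^\infty(\Om)$. Then $\sigma=\sigma_f$ belongs to $W^{1,2}(\Om)$, and
\begin{equation}\label{R1}
\|\sigma\|_{W^{1,2}}\le C\|f\|_{L^2}+C\|\kappa\sigma\|_{L^2}.
\end{equation}
Moreover, for every Lipschitz function $\eta$,
\begin{equation}\label{R2}
\int|\nabla(\eta\sigma)|^2\,dx\le C\int\eta^2f^2\,dx+C\int|\sigma|^2\big(|\nabla\eta|^2+\eta^2+\eta^2\kappa^2\big)\,dx.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the inequalities in $\Om^\tau$.} Let $u_\tau$ solve \eqref{pb} in $\Om^\tau$, and let $\sigma_\tau=\A(\nabla u_\tau)$. By (C), $\sigma_\tau\in W^{1,2}(\Om^\tau)\cap C(\overline{\Om^\tau})$. Where $\sigma_\tau\ne0$, the matrix $\nabla\sigma_\tau$ is the product of the positive definite matrix $\nabla\A(\nabla u_\tau)$, whose eigenvalues are mutually comparable, and of a symmetric matrix. Also, $\nabla\sigma_\tau=0$ a.e.\ on $\{\sigma_\tau=0\}$. Hence $\tr((\nabla\sigma_\tau)^2)\ge c|\nabla\sigma_\tau|^2$ a.e., as in \cite{ACCFM}. With $\mathcal Q(M)=\tr(M^2)-(\tr M)^2$ and $X=\eta\sigma_\tau$, this gives
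\begin{equation}\label{Q}
c|\nabla X|^2\le\mathcal Q(\nabla X)+C\eta^2f^2+C|\sigma_\tau|^2|\nabla\eta|^2.
\end{equation}

Let $N=\A(\nabla d)/|\A(\nabla d)|$ near $\partial\Om$, and extend $N$ to $\Om$ by a cutoff. Then $|N|\le1$ and $|\nabla N|\le C(1+\kappa)$. On $\partial\Om^\tau$, the gradient $\nabla u_\tau$ is parallel to $\nabla d$. Thus $X$ and $Y=(X\cdot N)N$ have the same trace. Since $\mathcal Q$ is a sum of $2\times2$ minors, $\int\mathcal Q(\nabla X)=\int\mathcal Q(\nabla Y)$. Moreover,
\[
\nabla Y=N\otimes\nabla(X\cdot N)+(X\cdot N)\nabla N,
\]
and $\mathcal Q$ vanishes on matrices of rank one. Therefore
\[
\int_{\Om^\tau}\mathcal Q(\nabla X)\le C\int_{\Om^\tau}\big(|\nabla X||X||\nabla N|+|X|^2|\nabla N|^2\big).
\]
By \eqref{Q} and Young's inequality, \eqref{R2} holds in $\Om^\tau$, with $C$ independent of $\tau$.

Take $\eta=1$. Since the domains are uniformly Lipschitz, $\|\sigma_\tau\|_{L^2}\le\e\|\sigma_\tau\|_{W^{1,2}}+C_\e\|\sigma_\tau\|_{L^1}$ uniformly in $\tau$. Together with \eqref{L1}, this gives \eqref{R1} in $\Om^\tau$.

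\emph{Step 2: the limit.} By comparison, $|u_\tau|\le u_{|f|}\le C_fU$. Since $|\nabla^2d|\le C/\delta$, the domain $\Om^\tau$ has an exterior ball of radius $c\tau$ at each boundary point. The barrier of (A) and Harnack's inequality for $U$ give
\[
|u_\tau|\le C_f\operatorname{dist}(\cdot,\partial\Om^\tau)\,U/\delta
\]
within distance $c\tau$ from $\partial\Om^\tau$. The same bound holds in the rest of $\Om^\tau$, because there $\operatorname{dist}(\cdot,\partial\Om^\tau)\approx\delta$. Interior gradient estimates now yield $|\sigma_\tau|\le C_fw$ in $\Om^\tau$.

The domains exhaust $\Om$, so $u_\tau\to u_f$ in $W^{1,p}_0(\Om)$, and $\sigma_\tau\to\sigma$ a.e.\ along a sequence. Since $\kappa w\in L^2(\Om)$, dominated convergence and lower semicontinuity give $\sigma\in W^{1,2}(\Om)$ and \eqref{R1}. For $f=f_0$, this and Proposition \ref{p:nondeg} show that $w\in L^2(\Om)$. We may then pass to the limit in \eqref{R2} as well.
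\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Clearly (ii) implies (i). By Maz'ya's truncation argument \cite[Chapter 2]{Mbook}, (iii) is equivalent to the trace inequality
\begin{equation}\label{trace}
\int_\Om v^2\,d\mu\le C\E(v)\qquad\text{for all }v\in C^{0,1}_{\rm loc}(\Om)\text{ vanishing on }B_0.
\end{equation}
Indeed, (iii) gives $4^k\mu(\{|v|\ge2^{k+1}\})\le C\int_{\{2^k<|v|<2^{k+1}\}}w^2|\nabla v|^2$, and we sum over $k\in\mathbb Z$. The converse is immediate. It remains to show that \eqref{trace} implies (ii), and that (i) implies \eqref{trace}.

\subsection{Reduction to a linear operator}
For bounded $F\ge0$ and $a\in\{0,1\}$, define on each box $Z_{r_0}$
\begin{align*}
\mathcal PF[x',t]&=\int_t^{r_0}\int\rho_r(x'-z')\,\frac Fw[z',r]\,dz'\,dr,\\
I_aF[x',t]&=\int_t^{r_0}r^a\fint_{B'_r(x')}\frac Fw[z',r]\,dz'\,\frac{dr}r.
\end{align*}
The function $\mathcal PF$ is locally Lipschitz. In the variables $(x',t)$ it satisfies
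\begin{equation}\label{PF}
\mathcal PF\le CI_1F\le CI_0F,\qquad|\nabla_{x'}\mathcal PF|\le CI_0F,\qquad w|\partial_t\mathcal PF|\le C\fint_{B_t'(x')}F[z',t]\,dz'.
\end{equation}

\begin{lemma}\label{l:red}
Assume that $\mu(\Om)<\infty$ and that, in each chart,
\begin{equation}\label{Pbdd}
\int_{Z_{r_0/2}}(\mathcal PF)^2\,d\mu\le C\|F\|_{L^2}^2\qquad\text{for all bounded }F\ge0.
\end{equation}
Then \eqref{est} holds.
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty(\Om)$, $\sigma=\sigma_f$, $F=\mathcal Mf$ and $\bar\sigma(x)=\fint_{B_{\delta(x)/8}(x)}|\sigma|$. For $z'\in B'_r(x')$ we have $r^{-n}\int_{B_r([x',0])}|f|\le CF[z',r]$ and $w[z',r]\approx w[x',r]$. So \eqref{potchart} gives $\bar\sigma\le Cw(\|f\|_{L^1}+\mathcal PF)$ in each box. Using the hypotheses, and \eqref{L1} away from the boundary, we get $\|\kappa\bar\sigma\|_{L^2}\le C\|f\|_{L^2}$.

By Proposition \ref{p:reilly}, $\sigma\in W^{1,2}(\Om)$. For $0<\e<1/8$, the pointwise Poincar\'e inequality on $B_{\e\delta(x)}(x)$ gives $|\sigma|\le C\e^{-n}\bar\sigma+C\e\delta\,\mathcal M(|\nabla\sigma|)$ a.e. Since $\kappa\delta\le2$,
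\[
\|\kappa\sigma\|_{L^2}\le C_\e\|f\|_{L^2}+C\e\|\nabla\sigma\|_{L^2}.
\]
Insert this into \eqref{R1} and take $\e$ small. This proves \eqref{est} for $f\in C_c^\infty(\Om)$. The general case follows by approximation and weak compactness.
\end{proof}

\begin{lemma}\label{l:hardy}
Let $a\in\{0,1\}$, $\e>0$ and $g\ge0$. Assume that
\[
\int_{\Om\cap B_r(y)}(r/\delta)^\e g\,dx\le Cr^{n-2a}w(y,r)^2\qquad\text{for all }y\in\partial\Om,\ 0<r<d_\Om.
\]
Then $\int_{Z_{r_0}}(I_aF)^2g\,dx\le C\|F\|_{L^2}^2$.
\end{lemma}

\begin{proof}
Since $\int_t^\infty(t/r)^\e\,dr/r=1/\e$, the Cauchy--Schwarz inequality gives
\[
(I_aF[x',t])^2\le C\int_t^{r_0}\Big(\frac rt\Big)^\e r^{2a}\fint_{B'_r(x')}\frac{F^2}{w^2}[z',r]\,dz'\,\frac{dr}r.
\]
Multiply by $g$ and integrate. By Fubini's theorem, the result is at most
\[
C\int_0^{r_0}\int_{B'_{2r_0}}F[z',r]^2\,\Big\{\frac{r^{2a-n}}{w[z',r]^2}\int_{Z_r(z')}(r/\delta)^\e g\,dx\Big\}\,dz'\,dr.
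\]
The expression in braces is bounded, by the hypothesis and (B).
\end{proof}

For locally bounded $g$, it suffices to check the hypothesis of this lemma for small $r$, by a covering argument. The same applies to \eqref{balls}.

\subsection{Sufficiency}\label{ss:suff}
Assume \eqref{trace}. Choosing $v=1$ near $\partial\Om$, we see that $\mu(\Om)<\infty$. We first prove that, with $\e=1/(2n)$,
\begin{equation}\label{doubling}
\int_{\Om\cap B_r(y)}(r/\delta)^\e w^2\,dx\le Cr^nw(y,r)^2\qquad\text{for }y\in\partial\Om\text{ and small }r.
\end{equation}

Let $\eta$ be a Lipschitz function supported in $B_{2r}(y)$. On this ball, $f_0=0$ and $|\sigma_{f_0}|\approx w$. By \eqref{R2} and \eqref{trace},
\[
\int_\Om|\nabla(\eta\sigma_{f_0})|^2\,dx\le C\int_\Om w^2\big(|\nabla\eta|^2+\eta^2\big)\,dx.
\]
Write $S_q(a)=(r^{-n}\int_{\Om\cap B_{ar}(y)}w^q)^{1/q}$, and let $q=2n/(n-1)$. Sobolev's inequality gives
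\[
S_q(a)\le C(b-a)^{-1}S_2(b)\qquad\text{for }1\le a<b\le2.
\]
Also $S_q(2)<\infty$, because $\sigma_{f_0}\in W^{1,2}(\Om)$. Interpolate $S_2$ between $S_1$ and $S_q$, and apply Young's inequality and (D). This gives $S_q(1)\le CS_1(2)$, and $S_1(2)\le Cw(y,r)$ by \eqref{cacc}. Since $\int_{\Om\cap B_r(y)}(r/\delta)^{1/2}\le Cr^n$, H\"older's inequality yields \eqref{doubling}.

By \eqref{doubling}, Lemma \ref{l:hardy} applies with $a=0$ and $g=w^2$. In view of \eqref{PF},
\[
\int_{Z_{r_0}}w^2\big((\mathcal PF)^2+|\nabla\mathcal PF|^2\big)\,dx\le C\|F\|_{L^2}^2.
\]
Let $\eta$ be a Lipschitz function on $\Om$ which equals $1$ on $Z_{r_0/2}$ and vanishes outside $Z_{3r_0/4}$. Applying \eqref{trace} to $v=\eta\,\mathcal PF$ gives \eqref{Pbdd}. Lemma \ref{l:red} now proves (ii).

\subsection{A Hardy inequality for stress fields}
For $X\in W^{1,2}(\Om;\R^n)$, let $X^*[x',t]$ be the essential supremum of $|X[x',\tau]|$ over $0<\tau<t$.

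\begin{lemma}\label{l:normal}
{\rm(a)} If the trace of $X$ is a.e.\ parallel to $\A(\nu)$, then $\|\kappa X^*\|_{L^2(Z_{r_0})}\le C\|X\|_{W^{1,2}(\Om)}$.

{\rm(b)} Let $f\in L^2(\Om)$ and $\sigma_f\in W^{1,2}(\Om)$. Then the trace of $\sigma_f$ is a.e.\ parallel to $\A(\nu)$, and $(|u_f|/\delta)^{p-1}\le C\sigma_f^*$ a.e.\ in $Z_{r_0}$.
\end{lemma}

\begin{proof}
(a) Let $X_0$ be the trace. We regard $X_0$ and $\nu$ as functions of $x'$. The map $\nu\mapsto\A(\nu)/|\A(\nu)|$ is an odd diffeomorphism of the sphere, and $|\nu(x')+\nu(z')|\ge c$ within a chart. Hence the angle between the lines spanned by $\A(\nu(x'))$ and $\A(\nu(z'))$ is at least $c|\nu(x')-\nu(z')|$. It follows that
\[
|X_0(x')|\,|\nu(x')-\nu(z')|\le C|X_0(x')-X_0(z')|.
\]
Since $\beta[x',t]^2\le C\fint_{B'_{Ct}(x')}|\nu(x')-\nu(z')|^2dz'$, integration in $t$ gives
\[
\int_{B'_{r_0}}\int_0^{r_0}|X_0(x')|^2\kappa[x',t]^2\,dt\,dx'\le C\int_{B'_{r_0}}\int_{B'_{Cr_0}}\frac{|X_0(x')-X_0(z')|^2}{|x'-z'|^n}\,dz'\,dx'.
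\]
By the trace theorem, this is at most $C\|X\|_{W^{1,2}}^2$. Finally, $X^*[x',t]\le|X_0(x')|+\int_0^t|\partial_nX[x',\tau]|\,d\tau$. The last term is handled by $\kappa\le C/t$ and the one-dimensional Hardy inequality.

(b) Write $u=u_f$. On almost every vertical segment, $\sigma_f$ is continuous up to the boundary. Hence so is $\nabla u=\A^{-1}(\sigma_f)$; call its boundary value $\xi(x')$. On almost every such segment, the truncations of $u$ are absolutely continuous and vanish at $t=0$. Therefore $u[x',t]=\int_0^t\partial_nu[x',\tau]\,d\tau$. This gives the pointwise bound, and shows that $u[x',t]/t\to\xi_n(x')$ as $t\to0$.

Fix $k>0$, and let $g_h(x',t)=T_{kh}u[x',ht]$ on $B'_{r_0}\times(0,1)$. Since $\sigma_f\in W^{1,2}(\Om)$, we have $\int_{\{\delta<2h\}}|\sigma_f|\le C_fh$. So \eqref{trunc} with $\eta=\min\{1,(2-\delta/h)_+\}$ gives
\[
\int_{\{\delta<h\}}|\nabla T_{kh}u|^p\,dx\le C_fkh.
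\]
Thus $\nabla_{x'}g_h$ is bounded in $L^p$ as $h\to0$. It tends weakly to zero, because $|g_h|\le kh$. On the set $\{|\xi_n|<k\}$ it also tends a.e.\ to $\xi'+\xi_n\nabla\phi$. As $k$ is arbitrary, $\xi'=-\xi_n\nabla\phi$ a.e. This says that $\xi$ is parallel to $\nu$.
\end{proof}

\subsection{Necessity}
Assume (i). Let $\mathcal V$ be the Hilbert space of all $v\in W^{1,2}_{\rm loc}(\Om)$ which vanish on $B_0$ and have finite norm $\E(v)^{1/2}$. By Poincar\'e's inequality, $\mathcal V$ embeds continuously in $L^2_{\rm loc}(\Om)$. We shall prove that $\mathcal V\subset L^2(\mu)$. The closed graph theorem then gives \eqref{trace}.

Let $v\in\mathcal V$; we may assume that $v\ge0$. Take a Whitney decomposition of $\Om$ into cubes $Q$ with sides $\ell_Q$. Choose it so fine that $\delta\approx\ell_Q$ on $Q^*=9Q\Subset\Om$. The cubes $Q^*$ have bounded overlap, and $Q^*$ contains the neighbours of $Q$. Let $\{\theta_Q\}$ be the usual smooth partition of unity, let $w_Q$ be the value of $w$ at the center of $Q$, and set
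\[
V=\sum_Q\theta_Q\fint_Qv,\qquad\gamma_Q=\Big(\fint_{Q^*}|\nabla v|^2\Big)^{1/2}.
\]
Poincar\'e's inequality gives $\fint_Q|v-V|^2\le C\ell_Q^2\gamma_Q^2$, as well as
\begin{equation}\label{V}
|\nabla V|+\ell_Q|\nabla^2V|\le C\gamma_Q\ \text{ on }Q,\qquad V\le C\E(v)^{1/2}\ \text{ on }\{\delta\ge\delta_0\}.
\end{equation}
For a large constant $K$, define
\[
f=K\E(v)^{1/2}f_0+K\sum_Qw_Q\gamma_Q\mathbf 1_{Q^*}.
\]
Then $\|f\|^2_{L^2}\le CK^2\E(v)$.

\medskip
\noindent\textbf{Claim.} If $K$ is large enough, then $u_f\ge UV^{1/(p-1)}$.
\medskip

Let $V_k$ be built from $\min\{v,k\}$ as $V$ is built from $v$. These functions increase to $V$ and satisfy \eqref{V} with the same $\gamma_Q$. Put $z=UV_k^{1/(p-1)}$ and fix $\e>0$. The set $\{z\ge\e\}$ is compact in $\Om$. Let $\tilde f\le f$ be the bounded function obtained by keeping in the sum only the cubes $Q$ which meet this set, and let $\tilde u=u_{\tilde f}\le u_f$. It suffices to show that $z\le\tilde u+\e$.

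Suppose that $z(x)\ge\tilde u(x)+\e$, and let $Q$ contain $x$. Then $Q$ has been kept. Compare $\tilde u$ with a multiple of $U$, and with the solution in $Q^*$ with constant datum $Kw_Q\gamma_Q$ and zero boundary values. By scaling, we obtain
\[
\tilde u(x)^{p-1}\ge K\E(v)^{1/2}U(x)^{p-1},\qquad\tilde u(x)^{p-1}\ge cKw_Q\gamma_Q\ell_Q^p\ge cK\ell_Q\gamma_QU(x)^{p-1}.
\]
Hence $V_k(x)>K\E(v)^{1/2}$, which for large $K$ forces $\delta(x)<\delta_0$. Moreover, the number $\omega=\ell_Q\gamma_Q/V_k(x)$ is at most $C/K$.

Near $x$ we can write
\[
\A(\nabla z)=V_k\,\A(\nabla U+Y),\qquad Y=\frac{U\,\nabla V_k}{(p-1)V_k}.
\]
By \eqref{V}, $|Y|+\delta|\nabla Y|\le C\omega U/\delta$ at $x$. For large $K$, Proposition \ref{p:nondeg} gives $|Y|\le\frac12|\nabla U|$. Subtracting the equation $\tr(\nabla\A(\nabla U)\nabla^2U)=0$, we find at $x$
\[
|\dv\A(\nabla U+Y)|\le C|\nabla U|^{p-3}|Y||\nabla^2U|+C|\nabla U|^{p-2}|\nabla Y|\le C\omega\,w/\delta.
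\]
Consequently $|\dv\A(\nabla z)(x)|\le Cw_Q\gamma_Q$, with $C$ independent of $K$. For large $K$ this is at most $\tilde f(x)$.

Thus $z-\e$ is a subsolution of the equation of $\tilde u$ in the open set $\{z-\e>\tilde u\}\Subset\Om$. By comparison, this set is empty. The Claim is proved.

\medskip
By the Claim, $wV\le(u_f/\delta)^{p-1}$. By (i) and Lemma \ref{l:normal}, it follows that $V\in L^2(\mu)$. Finally, since $\kappa\le2/\delta$,
\[
\int_\Om|v-V|^2\,d\mu\le C\sum_Qw_Q^2\gamma_Q^2|Q|\le C\E(v).
\]
Hence $v\in L^2(\mu)$, and the proof of Theorem \ref{t:main} is complete.\qed

\section{Proofs of the corollaries}\label{s:cor}

\begin{proof}[Proof of Corollary \ref{c:balls}]
If \eqref{est} holds, then so do \eqref{trace} and \eqref{doubling}. Applying \eqref{trace} to a cutoff function gives \eqref{balls} with $\e=0$. Conversely, assume \eqref{balls} with $\e>0$. Then $\mu(\Om)<\infty$, and Lemma \ref{l:hardy} applies with $a=1$ and $g=w^2\kappa^2$. By \eqref{PF} we get \eqref{Pbdd}, and Lemma \ref{l:red} gives \eqref{est}.
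\end{proof}

\begin{proof}[Proof of Corollary \ref{c:holder}]
Here $\kappa+|\nabla^2d|\le C\delta^{\alpha-1}$. Near $\partial\Om$, the dominant term in the Hessian of $d\pm d^{1+\alpha/2}$ is therefore $\pm c\,d^{\alpha/2-1}\nabla d\otimes\nabla d$. So these two functions are a subsolution and a supersolution, and comparison gives $w\approx1$. By Poincar\'e's inequality, a cutoff near $B_0$ and density, \eqref{trace} is equivalent to
\begin{equation}\label{unw}
\|\kappa v\|_{L^2}\le C\|v\|_{W^{1,2}}\qquad\text{for all }v\in W^{1,2}(\Om).
\end{equation}

If \eqref{unw} holds, then the field $-\nabla d/|\nabla d|$, cut off away from $\partial\Om$, is a multiplier of $W^{1,2}(\Om)$. It extends continuously to $\partial\Om$ with value $\nu$. Hence $\nu$ is a multiplier of $W^{1/2,2}(\partial\Om)$.

Conversely, let $\nu$ be a multiplier and let $v\in W^{1,2}(\Om)$. Then $v\nu$ is the trace of a field $X$ with $\|X\|_{W^{1,2}}\le C\|v\|_{W^{1,2}}$. Lemma \ref{l:normal}(a), with the identity in place of $\A$, bounds $\|\kappa X\|_{L^2}$. Since $|v|-|X|\in W_0^{1,2}(\Om)$, Hardy's inequality gives \eqref{unw}.

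If $\alpha>1/2$, then \eqref{balls} holds for $0<\e<2\alpha-1$. On the other hand, a multiplier of $W^{1/2,2}(\partial\Om)$ belongs to that space. So \eqref{est} fails in a $C^{1,1/2}$ domain having a chart $\phi(x')=\sum_{k\ge1}2^{-3k/2}\sin(2^kx_1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:large}]
We verify \eqref{balls}. Let $g=|\nabla^2\phi|$. Since $\nabla\phi$ is bounded, Poincar\'e's inequality gives the first of the following estimates. The second holds for measurable $S$ because $3/2<n-1$:
\begin{equation}\label{morrey}
\beta[x',t]^2\le Ct^{3/2}\fint_{B'_{Ct}(x')}g^{3/2},\qquad\int_Sg^{3/2}\le C|S|^{1-\frac3{2(n-1)}}.
\end{equation}
By integration,
\begin{equation}\label{box}
\int_{Z_r(z')}(r/\delta)^{1/4}\kappa^2\,dx\le Cr^{n-2}.
\end{equation}

\emph{Step 1: at each scale there are few rough points.} Fix $\eta>0$ and $t$. Suppose that $k$ disjoint balls $B'_{Ct}(x_i')$ satisfy $\beta[x_i',t]>\eta$. Applying \eqref{morrey} to their union gives $k\eta^2\le Ck^{1-3/(2n-2)}$. Hence $\{x':\beta[x',t]>\eta\}$ is covered by at most $C_\eta$ balls of radius $Ct$.

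\emph{Step 2: the weight grows slowly across flat scales.} We claim that for each $\e>0$ there are $\theta\in(0,1)$ and $\eta>0$ such that
\begin{equation}\label{flat}
\beta[x',t]\le\eta\qquad\Longrightarrow\qquad w[x',\theta t]\le\theta^{-\e}w[x',t].
\end{equation}
The set $\Delta([x',t])$ contains the graph over $B'_{t/(1+L)}(x')$. If $\eta$ is small in terms of $\theta$, the Lipschitz function $\phi$ is within $\theta t$ of an affine function on this ball. Then there is a ball of radius $ct$, disjoint from $\Om$, at distance at most $C\theta t$ from $[x',0]$. The barrier of (A) and \eqref{growth} give $U[x',\theta t]\le C\theta U[x',t]$. Thus $w[x',\theta t]\le Cw[x',t]$, with $C$ independent of $\theta$. Choosing $\theta^{-\e}\ge C$ proves \eqref{flat}.

\emph{Step 3: summation.} Fix $y=[y',0]$ and a small $r$, and let $r_j=\theta^jr$. To each point $[x',t]\in Z_r(y')$ assign the largest $j\ge0$ such that $r_j\ge t$ and $\beta[x',r_j]>\eta$. If there is none, assign $j=0$. By \eqref{flat}, Harnack's inequality and \eqref{growth},
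\[
w[x',t]\le C\Big(\frac{r_j}t\Big)^\e w[x',r_j]\le C\Big(\frac{r_j}t\Big)^\e\Big(\frac r{r_j}\Big)^{(p-1)(1-\alpha_0)}w(y,r).
\]
By Step 1, the points with a given index $j$ lie in at most $C_\eta$ boxes of size $Cr_j$. If $3\e\le1/4$, then \eqref{box} gives
\[
\int_{Z_r(y')}(r/\delta)^\e\,d\mu\le Cr^{n-2}w(y,r)^2\sum_{j\ge0}\theta^{\,j(n-2-2(p-1)(1-\alpha_0)-\e)}.
\]
If $p\le n/2$, then $2(p-1)(1-\alpha_0)<n-2$, and the series converges for small $\e$. If $\partial\Om\in C^1$, then $\beta\le\eta$ near $\partial\Om$, and only $j=0$ occurs for small $r$. In both cases Corollary \ref{c:balls} applies.

\emph{Step 4: failure for $p>n/2$.} Let $\Om$ be smooth away from the origin, and coincide near the origin with the cone $\{x_n>|x|\cos a\}$, where $\pi/2<a<\pi$. Its curvatures are $O(1/|x|)$, so they belong to $L^{n-1,\infty}$. The cone carries a positive $p$-harmonic function $h$ which vanishes on its boundary and is homogeneous of some degree $\gamma(a)>0$. It is known that
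\[
\lim_{a\to\pi}\gamma(a)=\max\{0,1-(n-1)/p\};
\]
see \cite{KrM} for $p\le n-1$ and \cite[Theorem A]{ALV} for $p>n-1$. Since $p>n/2$, we can choose $a$ with $2(p-1)(1-\gamma(a))>n-2$.

By Lemma \ref{l:sup} with $G=U$ and comparison, $h\le CU$ near the vertex. In a small cone around the axis we therefore have $w\ge c|x|^{(p-1)(\gamma(a)-1)}$, and also $\kappa\ge c/|x|$. Hence $\mu(\Om)=\infty$, and \eqref{trace} fails.
\end{proof}

\begin{remark}
Under \eqref{iso} one also has $\|\sigma_f\|_{W^{1,q}(\Om)}\le C_q\|f\|_{L^q(\Om)}$ for $1<q<2$. This follows from \eqref{est} by the penalization argument of De Filippis, Kuusi \& Mingione \cite{DKM}, applied in the whole domain. For bounded $f$ and $l>0$, let $v$ minimize $\int\frac1pH(\nabla v)^p+l|v-u_f|$ in $W_0^{1,p}(\Om)$. Then $v=u_g$, where $|g|\le l$ and $g=l\operatorname{sign}(u_f-v)$ on $S=\{v\ne u_f\}$. Testing the difference of the equations with $T_k(u_f-v)/k$ and letting $k\to0$ gives $l|S|\le\int_S|f|$. Outside $S$ we have $\nabla\sigma_f=\nabla\sigma_g$ and $f=g$ a.e. Hence \eqref{est} for $g$ yields
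\[
|\{|\nabla\sigma_f|>l\}|\le\frac Cl\int_{\{|f|>l/2\}}|f|+\frac C{l^2}\int_{\{|f|\le l\}}f^2.
\]
Integrate against $l^{q-1}dl$, and conclude by \eqref{L1} and approximation.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} H. Aikawa, N. Shanmugalingam, \emph{Carleson-type estimates for $p$-harmonic functions and the conformal Martin boundary of John domains in metric measure spaces}, Michigan Math. J. 53 (2005).

\bibitem{ALV} M. Akman, J. Lewis, A. Vogel, \emph{Note on an eigenvalue problem with applications to a Minkowski type regularity problem in $\R^n$}, arXiv:1906.01576.

\bibitem{AKS} M. Allen, D. Kriventsov, H. Shahgholian, \emph{The inhomogeneous boundary Harnack principle for fully nonlinear and $p$-Laplace equations}, arXiv:2010.11854.

\bibitem{A} C. A. Antonini, \emph{Smooth approximation of Lipschitz domains, weak curvatures and isocapacitary estimates}, arXiv:2311.00100.

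\bibitem{ACCFM} C. A. Antonini, A. Cianchi, G. Ciraolo, A. Farina, V. Maz'ya, \emph{Global second-order estimates in anisotropic elliptic problems}, arXiv:2307.03052.

\bibitem{APPP} C. A. Antonini, F. Pacella, C. C. Polvara, L. Provenzano, \emph{Regularity results for elliptic equations on cones}, arXiv:2608.00199.

\bibitem{BCDM} A. Kh. Balci, A. Cianchi, L. Diening, V. Maz'ya, \emph{A pointwise differential inequality and second-order regularity for nonlinear elliptic systems}, Math. Ann. 383 (2022).

\bibitem{B6} P. B\'enilan, L. Boccardo, T. Gallou\"et, R. Gariepy, M. Pierre, J. L. V\'azquez, \emph{An $L^1$-theory of existence and uniqueness of solutions of nonlinear elliptic equations}, Ann. Scuola Norm. Sup. Pisa 22 (1995).

\bibitem{CM17} A. Cianchi, V. Maz'ya, \emph{Quasilinear elliptic problems with general growth and merely integrable, or measure, data}, Nonlinear Anal. 164 (2017).

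\bibitem{CM18} A. Cianchi, V. Maz'ya, \emph{Second-order two-sided estimates in nonlinear elliptic problems}, Arch. Ration. Mech. Anal. 229 (2018).

\bibitem{CM19} A. Cianchi, V. Maz'ya, \emph{Optimal second-order regularity for the $p$-Laplace system}, J. Math. Pures Appl. 132 (2019).

\bibitem{DKM} C. De Filippis, T. Kuusi, G. Mingione, \emph{Nonlinear Calder\'on--Zygmund theorems}, arXiv:2612.00590.

\bibitem{DS} D. De Silva, O. Savin, \emph{A short proof of boundary Harnack principle}, J. Differential Equations 269 (2020).

\bibitem{DZ} H. Dong, H. Zhu, \emph{Gradient estimates for singular $p$-Laplace type equations with measure data}, arXiv:2102.08584.

\bibitem{Gi} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{Gr} P. Grisvard, \emph{Elliptic problems in nonsmooth domains}, Pitman, 1985.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen, O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

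\bibitem{KK} R. Korte, T. Kuusi, \emph{A note on the Wolff potential estimate for solutions to elliptic equations involving measures}, Adv. Calc. Var. 3 (2010).

\bibitem{KrM} I. N. Krol', V. Maz'ya, \emph{The absence of the continuity and H\"older continuity of the solutions of quasilinear elliptic equations near a nonregular boundary}, Trudy Moskov. Mat. Obshch. 26 (1972).

\bibitem{KM} T. Kuusi, G. Mingione, \emph{Linear potentials in nonlinear potential theory}, Arch. Ration. Mech. Anal. 207 (2013).

\bibitem{LN07} J. Lewis, K. Nystr\"om, \emph{Boundary behaviour for $p$ harmonic functions in Lipschitz and starlike Lipschitz ring domains}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem{LN10} J. Lewis, K. Nystr\"om, \emph{Boundary behavior and the Martin boundary problem for $p$ harmonic functions in Lipschitz domains}, Ann. of Math. 172 (2010).

\bibitem{Li85} G. M. Lieberman, \emph{Regularized distance and its applications}, Pacific J. Math. 117 (1985).

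\bibitem{Li88} G. M. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. 12 (1988).

\bibitem{M67} V. Maz'ya, \emph{Solvability in $\dot W_2^2$ of the Dirichlet problem in a region with a smooth irregular boundary}, Vestnik Leningrad. Univ. 22 (1967).

\bibitem{M73} V. Maz'ya, \emph{The coercivity of the Dirichlet problem in a domain with irregular boundary}, Izv. Vyssh. Uchebn. Zaved. Mat. (1973).

\bibitem{Mbook} V. Maz'ya, \emph{Sobolev spaces with applications to elliptic partial differential equations}, Springer, 2011.

\bibitem{MS} V. Maz'ya, T. Shaposhnikova, \emph{Theory of Sobolev multipliers}, Springer, 2009.

\bibitem{T} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984).

\bibitem{TW} N. S. Trudinger, X.-J. Wang, \emph{On the weak continuity of elliptic operators and applications to potential theory}, Amer. J. Math. 124 (2002).

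\end{thebibliography}

\end{document}
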